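# An Approximation Scheme for Weighted Stochastic Score Classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** A clinic grades its patients on a points scale. Each of $n$ tests has a cost, a probability of being positive, and a number of points that it awards when positive. Cutoffs divide the possible totals into $B$ classes. The clinic runs tests one at a time until the class is certain, and wants to minimize its expected cost. This is the weighted Stochastic Score Classification problem, for which the best previous guarantee was a constant factor. We give a randomized polynomial-time $(1+\varepsilon)$-approximation to the optimal adaptive strategy, for every fixed $\varepsilon>0$. The weights, costs, probabilities and number of classes are unrestricted, and the class is always determined exactly. We also show that the result cannot be extended in three natural directions. Under the randomized Exponential Time Hypothesis, there is no such scheme for two scores, or for tests with three outcomes. The non-adaptive problem is NP-hard to approximate within any factor below 2.

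## 1 Introduction

Suppose four medical tests are worth 8, 5, 2 and 1 points, and a total between 6 and 11 means moderate risk. If the first test is positive and the second is negative, the total must lie between 8 and 11, so the other two tests can be skipped. A good testing order reaches such a position cheaply. The difficulty is that the useful tests depend on the class, which is not known in advance.

Formally, an instance of the weighted *Stochastic Score Classification* (SSClass) problem has $n$ independent bits $X_i$. Bit $X_i$ equals 1 with probability $p_i\in(0,1)$, has an integer weight $a_i$, and can be tested at cost $c_i>0$. The *score* is $S=\sum_i a_iX_i$. Integers $\alpha_1<\dots<\alpha_{B+1}$ split its range into the *classes* $[\alpha_j,\alpha_{j+1}-1]$. All numbers are rational and written in binary.

A strategy tests bits until only one class remains possible, and we wish to minimize its expected cost. An *adaptive* strategy may choose each test using the earlier outcomes. A *non-adaptive* strategy follows a fixed permutation.

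With two classes, the problem is to evaluate a linear threshold function. This case is NP-hard, and Deshpande, Hellerstein and Kletenik gave a 3-approximation for it [4]. Gkenosis, Grammel, Hellerstein and Kletenik introduced the general problem [11]. They obtained the ratios $3(B-1)$ and $O(\log\sum_i|a_i|)$, and asked whether a constant ratio is possible. Ghuge, Gupta and Nagarajan showed that it is, even with a non-adaptive strategy [10]. They also gave an $O(d^2\log d)$-approximation for evaluating a function of $d$ halfspaces together with a witness.

Smaller ratios are known for unit weights. Plank and Schewior obtained $3+2\sqrt2$ [19]. For unit weights and unit costs, Grammel et al. obtained 2 [12]. Nielsen, Rohwedder and Schewior gave an approximation scheme for non-adaptive evaluation of $k$-of-$n$ functions with unit costs [17].

Approximation schemes for other adaptive problems have been based on *block-adaptive* strategies [2, 9, 16]. For stochastic knapsack, those schemes enlarge the capacity by a factor $1+\varepsilon$. We cannot move a cutoff in this way, since the reported class must be correct and may be exponentially narrow. For a non-adaptive knapsack problem, De used anti-concentration to avoid enlarging the capacity [3].

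## 2 Results and open questions

Our main result is a randomized polynomial-time approximation scheme (PTAS) for the weighted adaptive SSClass problem (Theorem 1). Randomness affects only the cost of the strategy, never its answer. The degree of the polynomial grows very quickly with $1/\varepsilon$, and we make no claim of practicality.

We complement this with lower bounds. Assuming the randomized Exponential Time Hypothesis (ETH), there is no PTAS for the intersection of two halfspaces, or for three classes when tests have three outcomes (Theorem 2). The best non-adaptive strategy is NP-hard to approximate within $2-\varepsilon$, even for two classes (Theorem 3). Thus a near-optimal decision tree is easier to find than a near-optimal permutation.

The scheme is built in stages. We start with instances in which few tests are expected to deviate from a default outcome. With many cutoffs, the effect of a deviation can depend in a complicated way on which test produced it, so we do not round these tests into types. We prove instead that the value of a state is nearly determined by a bounded number of statistics of the untested set. This combines the blocks of [2, 9] with weak regularity in the style of Frieze and Kannan [8] and with linear grouping [7].

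Next we convert many small fluctuations into a few rare deviations, using an online coupling that works for adaptive strategies. The coupling is a constructive form of Lindeberg's replacement argument, suggested by Krylov's smoothing of value functions [15]. It blurs the cutoffs slightly. We remove the blur by splitting the tests into layers. In each layer, with high probability, either the true class is wide enough that the blur can be repaired, or it is so narrow that every strategy needs almost the whole layer.

These steps give an error proportional to the total cost of all tests. To obtain a multiplicative guarantee, we show that a strategy with budget $T$ can be confined to tests of total cost $O_\varepsilon(T)$. This uses the critical scales of [10, 14]. We then run through a random increasing sequence of budgets.

Several questions remain. Can the general problem be approximated deterministically, or in time $f(\varepsilon)$ times a fixed polynomial? Is there a quasi-polynomial scheme for two scores? What is the best ratio for the non-adaptive problem?

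## 3 Table of Results

All entries allow arbitrary weights and costs.

| Problem | Earlier ratio | This paper |
|---|---|---|
| adaptive SSClass, any number of classes | $O(1)$ [10] | $1+\varepsilon$ [Sec. 6.2] |
| adaptive, intersection of two halfspaces | $O(1)$, with a witness [10] | no PTAS under randomized ETH [Sec. 7.1] |
| adaptive, three classes, three outcomes per test | | no PTAS under randomized ETH [Sec. 7.1] |
| non-adaptive SSClass | $O(1)$ [10] | $2-\varepsilon$ is NP-hard [Sec. 7.2] |

## 4 Further definitions and background

By complementing bits and discarding bits of weight zero, we assume $a_i>0$. For a set $A$ of tests we write $a(A)=\sum_{i\in A}a_i$, and likewise for other quantities.

Let $E$ be the set of all tests and $R$ the set not yet performed. The *window* is the interval $[\mathrm{lo},\mathrm{hi}]$, where $\mathrm{lo}=\sum_{i\in E\setminus R}a_iX_i$ and $\mathrm{hi}=\mathrm{lo}+a(R)$. The class is determined exactly when the window lies in one class.

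A *capped instance* consists of tests, a finite family $\mathcal I$ of closed intervals called *targets*, and a *cap* $T\ge0$. A strategy may stop at any time. It *succeeds* if its window then lies in a target. Its *loss* is the minimum of its cost and $T$ if it succeeds, and is $T$ otherwise. We may assume that it never spends more than $T$.

Let $\mathrm{opt}(\mathcal I)$, or just $\mathrm{opt}$, be the least expected loss. It is attained by a deterministic strategy. For $t\ge0$, the family $\mathcal I^{+t}$ is obtained by replacing each target $[\alpha,\omega]$ by $[\alpha-t,\omega+t]$. Targets may overlap unless we say otherwise.

A strategy is *efficient* if a randomized algorithm chooses its tests in polynomial time, for fixed accuracy parameters. We allow coins of rational bias; fair coins simulate these with exponentially small error. A quantity is *bounded* if it is at most a function of the fixed parameters. Throughout, $1/\delta$ is a sufficiently large integer.

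Put $q_i=p_i(1-p_i)$. We measure the fluctuation of the score at scale $t>0$ by
$$\Phi_E(t)=\sum_{i\in E}q_i\min(a_i/t,1)^2,$$
and set $\Phi_E(0)=q(E)$. This function is non-increasing, and $\Phi_E(\tau)\le(w/\tau)^2\Phi_E(w)$ for $0<\tau\le w$.

We use an inequality of Esseen [6]. If the $\xi_i$ are independent and the $\xi_i'$ are independent copies, then $\sum_i\xi_i$ falls in any given interval of length $t$ with probability
$$O\Big(\big(\textstyle\sum_i\mathbb E\min(|\xi_i-\xi_i'|/t,1)^2\big)^{-1/2}\Big).$$
For the score this gives
$$\sup_z\Pr[\,|S-z|\le t\,]=O\big(\Phi_E(t)^{-1/2}\big).\tag{1}$$

## 5 An additive approximation for capped instances

In this section we approximate $\mathrm{opt}$ to within $\delta\,c(E)$ when the targets are disjoint.

### 5.1 Instances with Rare Outcomes

We first work in a more general model. In a *walk instance*, test $i$ has a cost $c_i>0$ and two numbers $u_i^0,u_i^1\ge0$. It reveals a random variable $Y_i$ with at most three values, and these variables are independent. We assume $c(E)=1$ and $T\le1$.

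The *state* is $(s,R)$, where $R$ is the set of unperformed tests and $s=s_0+\sum_{i\notin R}Y_i$ for a given $s_0$. Its window is $[s-u^1(R),\,s+u^0(R)]$. The state *fits* if this window lies in a target. A strategy succeeds if it stops in a state that fits. Its *gain* is $T$ minus its loss.

Test $i$ *fires* if $Y_i\ne0$, which has probability $f_i$. Suppose that every $f_i\le1/2$ and that $f(E)\le r$ for a constant $r$. Define the *mass* $m_i=c_i+f_i$ and put $M=r+1$, so that $m(E)\le M$.

Our strategy performs $k$ batches of tests and gives up if two tests in one batch fire. It then performs one last set of tests, in the hope that none fires. We credit this last step with the value
$$W_0(s,R)=\max\Big(\{0\}\cup\{T-c(E\setminus R)-m(A):A\subseteq R,\ (s,R\setminus A)\text{ fits}\}\Big).$$
This much expected gain is achievable, because some test of $A$ fires with probability at most $f(A)$.

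With $k$ batches left, empty batches being allowed, the best value is
$$W_k(s,R)=\max_{A\subseteq R}\ \pi(A)\Big(W_{k-1}(s,R\setminus A)+\sum_{i\in A}\sum_{y\ne0}\frac{\Pr[Y_i=y]}{1-f_i}\,W_{k-1}(s+y,R\setminus A)\Big),\tag{2}$$
where $\pi(A)=\prod_{i\in A}(1-f_i)$. All these values lie in $[0,1]$.

**Claim 1.** *If $k\ge2M^2/\delta+M/\delta+1$, then $W_k(s_0,E)\ge T-\mathrm{opt}-3\delta$.*

*Proof.* Let $\sigma$ be an optimal deterministic strategy and put $\eta=\delta/M$. From the current node of $\sigma$, list the tests it would perform if none fired, omitting those we have already performed. The next batch is the longest initial segment of this list with mass at most $\eta$, or the first test alone if its mass exceeds $\eta$. After performing the batch, advance $\sigma$ through it, up to and including the first test that fires. Stop when $\sigma$ stops.

Two tests fire in a common batch with probability at most $\eta r\le\delta$. Otherwise, none of the tests that we performed and $\sigma$ omitted has fired. We therefore end with the same $s$ as $\sigma$ and with a subset of its set $R$, so our state fits if its state does. Each firing causes extra cost at most $\eta$, for an expected total of at most $\delta$.

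A batch with no firing and the batch after it have total mass greater than $\eta$. If $F$ tests fire, there are thus at most $2M/\eta+F+1$ batches. Finally, $\Pr[F>M/\delta]\le\delta$. ∎

Recurrence (2) ranges over exponentially many sets. For a partition $\Pi$ of $E$, define
$$d_\Pi(R,R')=\sum_{P\in\Pi}|m(R\cap P)-m(R'\cap P)|.$$
Refining $\Pi$ can only increase this distance. The following claim is proved in Appendix A.1.

**Claim 2.** *For fixed $k,\delta,M$ there are constants $N$ and $\eta>0$ such that, given $s$, the following can be computed in polynomial time:*

*(a) a partition $\Pi$ with at most $N$ cells such that $d_\Pi(R,R')\le\eta$ implies $|W_k(s,R)-W_k(s,R')|\le\delta$;*

*(b) for any given $R$, the value $W_k(s,R)$ to within $\delta$, and a choice attaining the maximum in its definition to within $\delta$.*

Take $k$ from Claim 1, and make each of the $k+1$ choices using Claim 2(b) with accuracy $\delta/(k+1)$. The expected gain is at least $T-\mathrm{opt}-4\delta$. After rescaling $\delta$, we have the following lemma.

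**Lemma 1.** *Fix $r$ and $\delta$. Walk instances with $\max_if_i\le1/2$ and $f(E)\le r$ have an efficient strategy with expected loss at most $\mathrm{opt}+\delta$.*

### 5.2 Replacing Small Fluctuations by Rare Outcomes

**Lemma 2.** *Fix $K$ and $\delta$. Consider a capped instance with $c(E)=1$ and $T\le1$, and a given $t\ge0$ with $\Phi_E(t)\le K$. There is an efficient strategy whose expected loss for $\mathcal I^{+t}$ is at most $\mathrm{opt}(\mathcal I)+\delta$.*

*Proof.* Let $\gamma\in(0,1)$ be a small rational constant, and call test $i$ *tiny* if $a_i\le\gamma t$. For a tiny test put $u_i^1=a_ip_i$. For any other test put $u_i^1=a_i$ if $p_i\ge1/2$, and $u_i^1=0$ otherwise. Let
$$u_i^0=a_i-u_i^1,\qquad Y_i=a_iX_i-u_i^1,\qquad s_0=u^1(E).$$
This walk instance has the same windows as the capped instance. A test that is not tiny fires with probability $\min(p_i,1-p_i)\le2q_i$. If $t=0$, Lemma 1 now applies, so assume $t>0$.

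Form a *surrogate* instance by replacing $Y_i$, for each tiny test, by a variable $Y_i'$. This variable is a uniformly random element of $\{-\gamma t,\gamma t\}$ with probability $q_ia_i^2/(\gamma t)^2\le1/4$, and is 0 otherwise. Both $Y_i$ and $Y_i'$ have mean 0, variance $q_ia_i^2$, and absolute value at most $\gamma t$. The surrogate satisfies Lemma 1 with $r=2K/\gamma^2$.

We show how to run a surrogate strategy $\sigma$ on the real instance. Scale the weights, the targets and $t$ so that $D=t/6$ and all values of the $Y_i$ and $Y_i'$ are integers. Let $\nu$ be the law of a sum of three independent uniform elements of $\{0,\dots,D-1\}$.

> **Algorithm 1: Running a surrogate strategy $\sigma$**
>
> 1. Draw $Z$ from $\nu$.
> 2. When $\sigma$ requests test $i$, perform it. If it is not tiny, report $Y_i$.
> 3. If it is tiny, draw $(z,y)$ from the product of $\nu$ and the law of $Y_i'$, conditioned on $z+y=Z+Y_i$. Give up if this event has probability zero. Otherwise report $y$ and set $Z\leftarrow z$.
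> 4. Stop when $\sigma$ stops.

Step 3 needs only three point probabilities of $\nu$, and inclusion–exclusion gives these explicitly.

The real sum minus the reported sum always equals the current $Z$ minus the initial $Z$. This has absolute value at most $t/2$. So if $\sigma$ succeeds for a family of targets, the real run succeeds for that family enlarged by $t/2$, at the same cost.

It remains to show that the reports have nearly the right law. Let $Z\sim\nu$, let $g:\mathbb Z\to[0,1]$, and put $G(v)=\mathbb E\,g(Z+v)$. Each of the three uniform summands of $Z$ absorbs one finite difference, so the third differences of $G$ are at most $8/D^3$ in absolute value. By Newton's formula, $G(v)$ differs from a fixed quadratic by at most $8|v|^3/D^3$ at every integer $v$. The first two moments of $Y_i$ and $Y_i'$ agree. Hence the total variation distance between $Z+Y_i$ and $Z+Y_i'$ is at most
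$$\epsilon_i=\frac8{D^3}\big(\mathbb E|Y_i|^3+\mathbb E|Y_i'|^3\big)=O(\gamma q_ia_i^2/t^2).$$

Call the joint law of the transcript of $\sigma$ and of $Z$ *ideal* if the transcript has its surrogate law and $Z\sim\nu$ is independent of it. If $Z+Y_i$ had the law of $Z+Y_i'$, Step 3 would take the ideal law to the next ideal law. Starting from the ideal law, the actual step therefore errs in total variation by at most the expectation of $\epsilon_i$ over the requested test. Applying further steps cannot increase a total variation distance, and each test is requested at most once. The total error is thus at most $\sum_i\epsilon_i=O(\gamma K)$.

The same argument works with $Y_i$ and $Y_i'$ exchanged. It shows that the surrogate optimum for $\mathcal I^{+t/2}$ is at most $\mathrm{opt}(\mathcal I)+O(\gamma K)$. Apply Lemma 1 to the surrogate with these targets and accuracy $\delta/2$, and run the result through Algorithm 1. Taking $\gamma$ small enough proves the lemma. ∎

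### 5.3 Restoring the Exact Targets

Anti-concentration of the score does not directly control where an adaptive strategy stops. The next lemma connects the two.

**Lemma 3.** *For every $\delta$ there is $\xi>0$ with the following property. Let $c(E)=1$, $T\le1$ and $t>0$. Suppose that, for every real $z$, the probability that $S+z$ is within $t$ of an endpoint of a target is at most $\xi$. Then an efficient strategy with expected loss $\ell$ for $\mathcal I^{+t}$ can be extended to an efficient strategy with expected loss at most $\ell+O(\delta)$ for $\mathcal I$.*

*Proof.* Suppose the strategy stops with its window inside $[\alpha-t,\omega+t]$, where $[\alpha,\omega]\in\mathcal I$. We try to raise $\mathrm{lo}$ to at least $\alpha$. Afterwards we lower $\mathrm{hi}$ in the same way, exchanging the roles of the outcomes 0 and 1.

Let $U$ be the set of unperformed tests of cost at most $\delta^3$, and put $\lambda_i=p_i\min(a_i/t,1)$.

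*Case 1: $\lambda(U)\ge\delta^{-2}$.* Sort $U$ by decreasing $\lambda_i/c_i$, and perform the shortest prefix $A$ with $\lambda(A)\ge\delta\lambda(U)$. It costs at most $\delta+\delta^3$. The sum $\sum_{i\in A}\min(a_i/t,1)X_i$ has mean at least $1/\delta$ and variance at most its mean. By Chebyshev's inequality it is at least 1 with probability $1-O(\delta)$. In that event $\mathrm{lo}$ rises by at least $t$.

*Case 2: $\lambda(U)<\delta^{-2}$.* Perform all tests of $U$ with $a_i\ge t$ and $p_i\ge1/2$. There are at most $2\delta^{-2}$ of them, so they cost at most $2\delta$. Let $\mathcal F$ be the event that this case occurs and that $\mathrm{lo}<\alpha$ afterwards.

Condition on any history in $\mathcal F$. Since $1-p\ge4^{-p}$ for $p\le1/2$, the remaining tests of $U$ with $a_i\ge t$ are all 0 with probability at least $4^{-\delta^{-2}}$. Independently, by Markov's inequality, the tests of $U$ with $a_i<t$ contribute at most $2\delta^{-2}t$ to the score with probability at least $1/2$. When both events occur,
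$$S-a(F)\in[\alpha-t,\ \alpha+2\delta^{-2}t],$$
where $F$ is the set of unperformed tests that have outcome 1 and cost more than $\delta^3$.

There are at most $2^{\delta^{-3}}$ possible sets $F$, and the displayed interval is covered by $\delta^{-2}+1$ intervals of length $2t$. A union bound over the corresponding shifts gives
$$\tfrac12\,4^{-\delta^{-2}}\Pr[\mathcal F]\le2^{\delta^{-3}}(\delta^{-2}+1)\,\xi.$$
For small enough $\xi$, we get $\Pr[\mathcal F]\le\delta$.

The two repairs together cost $O(\delta)$ and fail with probability $O(\delta)$. ∎

We will verify the hypothesis of Lemma 3 using the following bound.

**Lemma 4.** *Let $0<\tau\le w$, and suppose that $\Lambda=\frac{\Phi_E(\tau)-\Phi_E(w)}{2\Phi_E(w)+1}\ge1$. If the points of a set $\mathcal P\subset\mathbb R$ are pairwise at least $w$ apart, then $S$ is within $\tau$ of $\mathcal P$ with probability $O(\Lambda^{-1/3})$.*

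*Proof.* Tests with $a_i\ge w$ contribute equally to $\Phi_E(\tau)$ and $\Phi_E(w)$. The others therefore contribute at least $\Phi_E(\tau)-\Phi_E(w)$ to $\Phi_E(\tau)$. Split them greedily into at most $2\Phi_E(w)+1$ groups, each with $\sum q_ia_i^2\le w^2$. Some group $G$ has $\Phi_G(\tau)\ge\Lambda$.

Condition on the outcomes outside $G$. The score is within $Lw$ of its conditional mean except with probability $L^{-2}$. For $L\ge1$, only $O(L)$ points of $\mathcal P$ are within $\tau$ of that range. By (1), each accounts for probability $O(\Lambda^{-1/2})$. Take $L=\Lambda^{1/6}$. ∎

### 5.4 Splitting the Tests into Layers

Now let the targets be disjoint and the cap $T$ arbitrary. Scale the costs and the cap so that $c(E)=1$. Put $J=1/\delta$, and let $K$ be a sufficiently large constant depending on $\delta$. Before any testing, we partition $E$ into layers $G_1,G_2,\dots$

Start with $E_1=E$, and suppose that $E_h$ is nonempty. If $\Phi_{E_h}(0)\le K^J$, then $G_h=E_h$ is the last layer. In this case we put $t_h=0$ and $E_{h+1}=\emptyset$, and call every target *$h$-wide*.

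Otherwise, for $0\le j\le J$, let $\theta_j$ be the largest integer power of 2 with $\Phi_{E_h}(\theta_j)\ge K^j$. Then $\Phi_{E_h}(\theta_j)<4K^j$, and the $\theta_j$ decrease. For $1\le j\le J$, the events
$$\{S\text{ lies in a target whose length is in }[\theta_j,\theta_{j-1})\}$$
are disjoint, so one of them has probability at most $\delta$. Estimate their probabilities to within $\delta$ from simulated scores, and choose the $j$ with the smallest estimate. Put
$$\tau_h=\theta_j,\quad w_h=\theta_{j-1},\quad t_h=\tau_h/\delta,\quad G_h=\{i\in E_h:a_i\ge t_hc_i\},\quad E_{h+1}=E_h\setminus G_h.$$
Call a target *$h$-narrow* if its length is less than $\tau_h$, *$h$-wide* if its length is at least $w_h$, and *$h$-medium* otherwise.

We have $a(E_{h+1})\le t_h$. Also $w_h/\tau_h\ge\sqrt K/2$, so $t_h\le w_h$. The tests of $E_{h+1}$ contribute at most $a(E_{h+1})/\tau_h\le1/\delta$ to $\Phi_{E_h}(\tau_h)$. Hence
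$$\Phi_{G_h}(\tau_h)\ge K^j-1/\delta,\qquad\Phi_{G_h}(w_h)\le4K^{j-1},\qquad\Phi_{G_h}(t_h)\le4K^J.\tag{3}$$
In particular $G_h$ is nonempty, so there are at most $n$ layers.

With polynomially many samples, all estimates are accurate with probability at least $1-\delta$. In that event, for every $h$, the score lies in an $h$-medium target with probability at most $3\delta$. Therefore
$$\mathbb E\sum_hc(G_h)\,\mathbf 1[S\text{ lies in an }h\text{-medium target}]\le4\delta.\tag{4}$$

Let $s_h$ be the total score of the layers before $h$. The *instance of layer $h$* has the tests $G_h$, the targets
$$\mathcal I_h=\{[\alpha-s_h,\ \omega-s_h-a(E_{h+1})]:[\alpha,\omega]\text{ is }h\text{-wide}\},$$
and the cap $T_h$ defined by $T_1+\dots+T_h=\min(T,c(G_1\cup\dots\cup G_h))$. Note that $T_h\le c(G_h)$. Once the earlier layers have been performed, success in this instance implies success in the original one.

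Rescale the costs of the layer to sum to 1, and apply Lemma 2 to the targets $\mathcal I_h^{+t_h}$ with $t=t_h$. This gives a strategy for $\mathcal I_h^{+2t_h}$.

If $t_h>0$, we then apply Lemma 3 with $t=2t_h$. To check its hypothesis, note that the left endpoints of $\mathcal I_h$ are at least $w_h$ apart, because the original targets are disjoint. The same holds for the right endpoints. By (3) and Lemma 4, applied to $O(1/\delta)$ translates of these two sets, any shift of the layer's score is within $2t_h$ of an endpoint with probability $O(K^{-1/3}/\delta)$. This is at most $\xi$ when $K$ is large.

We thus have an efficient strategy $\sigma_h$ whose loss $\ell_h$ for $\mathcal I_h$ satisfies
$$\mathbb E[\ell_h\mid\text{earlier layers}]\le\mathrm{opt}(\mathcal I_h^{+t_h})+O(\delta)\,c(G_h).\tag{5}$$

> **Algorithm 2: The layered strategy**
>
> For $h=1,2,\dots$, run $\sigma_h$ and then perform the rest of $G_h$. Halt as soon as the window of the original instance lies in a target.

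**Lemma 5.** *For disjoint targets, Algorithm 2 has expected loss at most $\mathrm{opt}+O(\delta)\,c(E)$.*

*Proof.* Fix the layers. Define $\ell_h$ for every layer by imagining that the algorithm does not halt early. Let $\ell_0=T-\sum_hT_h$ if $S$ lies in no target, and $\ell_0=0$ otherwise.

The algorithm's loss is at most $\sum_{h\ge0}\ell_h$. Indeed, every layer completed without success has $\ell_h=T_h$. If success comes after spending $z$ in layer $h$, then $\ell_h\ge\min(T_h,z)$. If success never comes, then $S$ lies in no target and the sum equals $T$.

Let $\sigma$ be an optimal strategy for the original instance, and let $g_h$ be the amount it spends on $G_h$. Put $b_h=\min(T_h,g_h)$ if $\sigma$ succeeds with an $h$-wide target, and $b_h=T_h$ otherwise.

We can run $\sigma$ on the instance of layer $h$ by supplying the known outcomes of the earlier layers and simulating the later ones. Let $[\mathrm{lo},\mathrm{hi}]$ be the resulting window of the layer. The window of $\sigma$ has left end at most $s_h+\mathrm{lo}+a(E_{h+1})$ and right end at least $s_h+\mathrm{hi}$. Since $a(E_{h+1})\le t_h$, success of $\sigma$ with an $h$-wide target implies success for $\mathcal I_h^{+t_h}$. By (5),
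$$\mathbb E\,\ell_h\le\mathbb E\,b_h+O(\delta)\,c(G_h).$$

We now compare $\ell_0+\sum_hb_h$ with the loss of $\sigma$. If $\sigma$ fails, this sum is at most its loss $T$. Suppose instead that it succeeds with a target $I$. Then $\ell_0=0$, and the loss of $\sigma$ is $\sum_hg_h$.

- If $I$ is $h$-wide, then $b_h\le g_h$.
- If $I$ is $h$-medium, then $b_h\le c(G_h)$. These terms are covered by (4).
- If $I$ is $h$-narrow, then $b_h-g_h$ is at most the cost of the tests of $G_h$ that $\sigma$ omits.

Let $\tau$ be the smallest $\tau_h$ among the layers for which $I$ is narrow. All the tests that $\sigma$ omits have total weight at most the length of $I$, which is less than $\tau$. Every test in these layers has $c_i\le\delta a_i/\tau$. So the omitted tests in all these layers together cost at most $\delta$. Taking expectations proves the lemma. ∎

## 6 A PTAS for the weighted adaptive SSClass problem

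### 6.1 Reducing the Total Cost

The total cost $c(E)$ may be far larger than the cap. The next lemma, proved in Appendix A.2, lets us discard most of it.

**Lemma 6.** *For every $\delta$ there is a constant $C$ with the following property. Given a capped instance, one can compute in polynomial time a set $P$ of tests with $c(P)\le CT$, such that some strategy using only $P$ has expected loss at most $\mathrm{opt}+O(\delta)T$.*

Never performing the tests outside $P$ is equivalent to deleting them and replacing each target $[\alpha,\omega]$ by $[\alpha,\omega-a(E\setminus P)]$, dropping empty intervals. Disjoint targets stay disjoint. Applying Lemma 5 with accuracy $\delta/C$, and then rescaling $\delta$, gives the following.

**Corollary 1.** *For every fixed $\delta$, capped instances with disjoint targets have an efficient strategy with expected loss at most $\mathrm{opt}+\delta T$.*

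### 6.2 Removing the Cap

Consider an SSClass instance whose class is not determined at the start, and let $\mathsf{OPT}$ be its optimal adaptive cost. Fix an integer $L\ge8$ and put $\delta=4^{-L}/8$.

> **Algorithm 3: The approximation scheme**
>
> Set $T_0=\min_ic_i/L$. For $j=1,2,\dots$, while the class is undetermined:
>
> 1. Choose $l$ uniformly from $\{L+1,\dots,2L\}$, and set $T_j=2^lT_{j-1}$.
> 2. Run the strategy of Corollary 1 on the unperformed tests with cap $T_j$, spending at most $T_j$. The targets are the classes, shifted by the score observed so far.
> 3. If it fails and $T_j\ge c(E)$, perform all remaining tests.

There are polynomially many rounds, and the cost of each round is at most the loss incurred in Step 2.

**Theorem 1.** *For every fixed $\varepsilon>0$, Algorithm 3 with $L\ge\max(8,12/\varepsilon)$ is a randomized polynomial-time strategy for the weighted adaptive SSClass problem. It always determines the class, and its expected cost is at most $(1+\varepsilon)\mathsf{OPT}$.*

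*Proof.* Imagine that all the caps are drawn in advance. Let $I_j$ be the indicator that round $j$ is reached, and put
$$V=\sum_{j\ge1}\mathbb E[I_jT_{j-1}].$$
Let $v_j(T)$ be the optimal expected loss, with cap $T$, of the instance remaining at the start of round $j$. Set $v_j=0$ if the round is not reached.

Let $C^*$ be the cost of a fixed optimal strategy for the original instance, on the same outcomes. That strategy can be run on any remaining instance by skipping known tests. Hence, for any $T\ge T_{j-1}$ determined by the caps,
$$\mathbb E\,v_j(T)\le\mathbb E[I_j\min(C^*,T)]\le\mathbb E[I_jT_{j-1}]+\mathbb E[\min(C^*,T)-\min(C^*,T_{j-1})].\tag{6}$$
Take $T=T_j$ and sum over $j$. Since $\delta T_j\le T_{j-1}/8$, the expected cost of the algorithm is at most $\mathsf{OPT}+\frac98V$.

To bound $V$, evaluate the strategy of round $j$ under the smaller cap $T_j/2$. Its loss never increases, and it falls by $T_j/2$ whenever the strategy fails. Thus
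$$\tfrac12\mathbb E[I_{j+1}T_j]\le\mathbb E[v_j(T_j)-v_j(T_j/2)]+\tfrac18\mathbb E[I_jT_{j-1}].$$
The function $v_j$ does not depend on the choice of $l$ in round $j$. Averaging over $l$, the differences telescope, so the first term on the right is at most $\mathbb E\,v_j(4^LT_{j-1})/L$.

Since $4^LT_{j-1}\le T_{j+1}$, inequality (6) gives $\sum_j\mathbb E\,v_j(4^LT_{j-1})\le V+2\,\mathsf{OPT}$. Consequently
$$\frac{V-T_0}2\le\frac{V+2\,\mathsf{OPT}}L+\frac V8.$$
As $L\ge8$ and $T_0\le\mathsf{OPT}/L$, we get $V\le10\,\mathsf{OPT}/L$. The expected cost is therefore at most $(1+12/L)\mathsf{OPT}$. ∎

## 7 Hardness of approximation for related problems

### 7.1 Two Scores, or Three Outcomes

Randomized ETH, together with the sparsification lemma [13], says that no bounded-error algorithm decides satisfiability of 3-CNF formulas with $m$ clauses in time $2^{o(m)}$.

We use the following consequence of Dinur's PCP theorem [5] and the reductions of Papadimitriou and Yannakakis [18]. There are constants $\Delta$ and $g>0$, and a polynomial-time map from such formulas to pairs consisting of a graph and an integer $k$. The graph has $N\le m(\log m)^{O(1)}$ vertices and maximum degree at most $\Delta$. Its minimum vertex cover has size at most $k$ if the formula is satisfiable, and at least $k+2gN$ otherwise.

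Our reduction lists sets of about $\sqrt N$ vertices, as in the birthday repetition of Aaronson, Impagliazzo and Moshkovitz [1].

**Theorem 2.** *Assume randomized ETH. There is $\varepsilon_0>0$ such that no efficient strategy is a $(1+\varepsilon_0)$-approximation for either of these adaptive problems:*

*(a) evaluating the AND of two linear threshold functions of independent bits, with weights of either sign;*

*(b) score classification with three classes, where each test contributes one of at most three given integers to the score.*

*Proof.* Number the vertices $1,\dots,N$. Put $w(D)=\sum_{v\in D}2^v$, and let $W$ be the value of $w$ on the whole vertex set. Call a set $D$ *good* if it contains an edge and $|D|\le2\sqrt N$.

Each vertex $v$ is a binary test of cost 1, positive with probability $p=1/\lceil\sqrt{\Delta N}\rceil$. It *supplies* the vector $(2^v,0)$ if positive and $(0,2^v)$ if negative. Let $X$ be the set of positive vertices. Then $\theta=\Pr[X\text{ is not good}]\ge1/2$, and $\Pr[|X|>2\sqrt N]=o(1)$.

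Put $\pi_0=1-e^{-g/(8\Delta)}$, $L=\lceil1/\pi_0\rceil$ and $H=(L+1)N$. For each good $D$, add a test called a *key*, with cost $H$ and supply $(W-w(D),w(D))$. Add also a *master key*, with cost $2H$ and supply $(W,W)$. Each key has a *usual* outcome, as follows.

- For (a), a key is a bit that delivers its supply when it has its usual value 1. The two threshold functions say that the two coordinates of the total supply are at least $W$.
- For (b), a key with supply $(y,z)$ contributes $-y$, $0$ or $z$, and 0 is usual. Vertex $v$ contributes $2^v$ if positive and 0 otherwise. The middle class is $[S_{\min}+W,\,S_{\max}-W]$, where $S_{\min}$ and $S_{\max}$ are the extreme possible scores.

Make the other outcomes so unlikely that the probability of any unusual key is at most the reciprocal of the total cost. Conditioning on all keys being usual then changes any expected cost by at most 1, and we condition on this from now on. The instance has size $2^{O(\sqrt N\log N)}$.

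In (a) the function is then true, and in (b) the score is in the middle class. In both problems, testing may stop exactly when the performed tests supply at least $(W,W)$.

The two coordinates supplied by all the vertices sum to $W$, and so do those of each ordinary key. Hence a strategy must either spend at least $2H$ on keys, or test every vertex and buy the key of the good set $X$. Define its *excess* to be its cost minus $N+H$ if $X$ is good, and its cost minus $2H$ otherwise. The excess is nonnegative. When $X$ is not good, it is at least the number of vertices tested.

Suppose there is a vertex cover of size at most $k$. Test it, and then test the neighbors of its positive vertices. If this reveals an edge inside $X$, test all the vertices. Buy the key of $X$ if $X$ is good, and the master key otherwise. The expected excess is at most $\theta k+o(N)$.

Now suppose every vertex cover has size at least $k+2gN$, and consider any strategy. Let $\beta$ be the probability that it stops *early*, meaning after at most $k+gN$ vertex tests. In that event it has spent at least $2H$ on keys, and the untested vertices contain a matching of size at least $gN/2$. Given the history, some edge of this matching lies in $X$ with probability at least $1-(1-p^2)^{gN/2}\ge\pi_0$. Stopping early when $X$ is good has excess at least $H-N=LN$. The expected excess is therefore at least
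$$(k+gN)(\theta-\beta)+LN(\pi_0\beta-o(1))\ \ge\ \theta k+gN/2-o(N).$$
This bound also holds when the excess is truncated at $LN$.

The optimal cost is at most $2H+1$. Put $\varepsilon_0=g/(20(L+1))$. In the satisfiable case, a $(1+\varepsilon_0)$-approximation has expected excess at most $\theta k+gN/10+o(N)$. We can distinguish the two cases by estimating $\theta$ and the mean truncated excess from a constant number of simulated runs. This takes time $2^{O(\sqrt N\log N)}=2^{o(m)}$. ∎

The proof of (a) also applies when a witness is required, as in [10], or when both threshold functions must be evaluated.

### 7.2 The Non-adaptive Problem

**Theorem 3.** *For every fixed $\varepsilon>0$, it is NP-hard to find a permutation whose expected cost is within a factor $2-\varepsilon$ of the best permutation for the weighted SSClass problem, even when $B=2$.*

*Proof.* Take a Subset Sum instance with positive integers $b_1,\dots,b_m$ and target $k\ge1$, and fix a small rational $\eta>0$. Create $m+1$ tests of cost 1. The first $m$ have weights $3b_i$ and probability $1/2$. The last has weight $3k-1$ and probability $\eta$.

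Add two tests $y$ and $z$, each of weight 1 and cost $H=(m+1)2^m/\eta^2$, with probabilities $1-\eta$ and $\eta$ respectively. The upper class consists of the scores that are at least $3k+1$.

Let $V$ be the score of the unit-cost tests. They leave the class undetermined only if $V\in\{3k,3k-1\}$. Put
$$\pi_1=\Pr[V=3k],\qquad\pi_2=\Pr[V=3k-1]=\eta2^{-m}.$$
If the Subset Sum instance has a solution, then $\pi_1\ge(1-\eta)2^{-m}$. Otherwise $\pi_1=0$. Note that $m+1=\eta H\pi_2$.

If $V=3k$ and $z=0$, then $y$ must be tested. So every permutation with $z$ before $y$ costs at least $2(1-\eta)H\pi_1$. If $V=3k-1$ and $y=1$, then $z$ must be tested. So every permutation with $y$ before $z$ costs at least $2(1-\eta)H\pi_2$.

When there is a solution, testing the unit-cost tests, then $y$, then $z$ costs at most $(1+O(\eta))H\pi_1$. When there is none, testing the unit-cost tests, then $z$, then $y$ costs at most $(1+2\eta)H\pi_2$. For small $\eta$, a $(2-\varepsilon)$-approximation therefore places $y$ before $z$ exactly when there is a solution. ∎

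## A Omitted Proofs

### A.1 Proof of Claim 2

In this proof, $O(\cdot)$ may depend on $M$. It suffices to obtain accuracy $O(\delta)$. We begin with three facts about partitions. Each construction takes polynomial time, and the resulting sizes and tolerances depend only on $M$ and on the given sizes and tolerances.

**Fact 1 (linear sums).** *Given estimates, accurate to $O(\delta)$, of numbers $g_i\in[0,2]$, one can find a bounded partition $\Pi$ such that, for all $A$ and $A'$,*
$$\Big|\sum_{i\in A}m_ig_i-\sum_{i\in A'}m_ig_i\Big|=O(\delta+d_\Pi(A,A')).$$

*Proof.* Round the estimates to multiples of $\delta$, and group together tests with equal rounded values. ∎

**Fact 2 (transfer).** *Given a bounded partition $\Pi$ and $\eta>0$, one can find a bounded refinement $\Pi^+$ and $\eta^+\in(0,\eta]$ with the following property. Each set $R'$ has a polynomial-time computable list of* canonical *subsets. If $d_{\Pi^+}(R,R')\le\eta^+$ and $A\subseteq R$, then some canonical $A'\subseteq R'$ satisfies*
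$$d_\Pi(A,A')\le\eta,\qquad d_\Pi(R\setminus A,R'\setminus A')\le\eta.$$

*Proof.* Put $\eta^+=\eta/(|\Pi|+2)$. Obtain $\Pi^+$ by making each test of mass greater than $\eta^+$ a cell of its own. Call $A'\subseteq R'$ canonical if it meets each cell $P$ of $\Pi^+$ in an initial segment of $R'\cap P$, in index order. There are at most $(n+1)^{|\Pi^+|}$ such sets.

The sets $R$ and $R'$ contain the same tests of mass greater than $\eta^+$. Let $A'$ agree with $A$ on these. In each other cell $P$, take the longest initial segment of $R'\cap P$ with mass at most $m(A\cap P)$. It falls short of that mass by at most $\eta^++|m(R\cap P)-m(R'\cap P)|$. Thus $d_{\Pi^+}(A,A')\le(|\Pi|+1)\eta^+$. The distance between $R\setminus A$ and $R'\setminus A'$ is larger by at most $\eta^+$. ∎

**Fact 3 (regularity).** *Let $\Pi_i$, for $i\in E$, be partitions with at most $N$ cells each, and let $\eta>0$. One can find a bounded partition $\Pi$ and $\eta'>0$ with the following property. If $d_\Pi(U,U')\le\eta'$, then the indices $i$ with $d_{\Pi_i}(U,U')>\eta$ have total mass $O(\delta)$.*

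*Proof.* Let $K_i(j,j')$ be the indicator that $j$ and $j'$ share a cell of $\Pi_i$. Put $\mu_i=m_i/m(E)$ and $K=\sum_i\mu_iK_i$. Draw $i_1,\dots,i_l$ independently from $\mu$, and let $\hat K$ be the average of $K_{i_1},\dots,K_{i_l}$. Each entry of $\hat K$ has the corresponding entry of $K$ as its mean, and has variance at most $1/l$. So some tuple satisfies
$$\sum_{j,j'}m_jm_{j'}|\hat K(j,j')-K(j,j')|\le M^2/\sqrt l.$$
Find one by exhaustive search, and let $\Pi$ be the common refinement of $\Pi_{i_1},\dots,\Pi_{i_l}$.

For $v=\mathbf 1_U-\mathbf 1_{U'}$ we have
$$\sum_{j,j'}m_jm_{j'}v_jv_{j'}K_i(j,j')=\sum_{P\in\Pi_i}\big(m(U\cap P)-m(U'\cap P)\big)^2.$$
This lies between $d_{\Pi_i}(U,U')^2/N$ and $d_{\Pi_i}(U,U')^2$. Comparing $K$ with $\hat K$ gives
$$\sum_i\mu_i\,d_{\Pi_i}(U,U')^2\le N\big(d_\Pi(U,U')^2+M^2/\sqrt l\big).$$
Choose constants $l$ and $\eta'$ that make the right side at most $\delta\eta^2$, and apply Markov's inequality. ∎

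We now prove Claim 2 by induction on $k$, for all accuracies at once.

**The case $k=0$.** Call a test *light* if $m_i\le\delta$. For each $b\in\{0,1\}$, order the light tests by decreasing $u_i^b/m_i$, and cut this order into a bounded number of consecutive groups of mass at most $2\delta$. Let $\Pi$ be a bounded partition that refines both groupings and in which every other test is a singleton. Refine it further by Fact 1 with $g_i=c_i/m_i$.

To *trim* a set $U'$, take for each of the two orders the shortest initial segment of its light tests with mass at least $3\delta$, or all its light tests if there is no such segment. Delete both segments. The resulting set $U''$ has lost mass at most $8\delta$.

Suppose that $d_\Pi(U,U')\le\delta$. Then $U$ and $U'$ agree outside the light tests. For each prefix $Q$ of either order, $m(U'\cap Q)\le m(U\cap Q)+3\delta$. Hence
$$m(U''\cap Q)\le\max\big(0,\,m(U'\cap Q)-3\delta\big)\le m(U\cap Q).$$
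On the light tests, $u^b$ is a nonnegative combination of these prefix masses. So $u^b(U'')\le u^b(U)$ for both $b$, and $(s,U'')$ fits whenever $(s,U)$ does.

Apply Fact 2 to $\Pi$ with $\eta=\delta$, and let $d_{\Pi^+}(R,R')\le\eta^+$. For any feasible $A$ in the definition of $W_0(s,R)$, take the corresponding canonical $A'$ and trim $R'\setminus A'$ to get $U''$. Then $R'\setminus U''$ is feasible for $W_0(s,R')$, and its mass is at most $m(A)+9\delta$. Also $|c(R)-c(R')|=O(\delta)$. By symmetry this proves (a), with the partition $\Pi^+$.

For (b), take $R'=R$ and try every canonical subset, followed by trimming. Return the best feasible result, or give up if none has positive value.

**The inductive step.** Fix $s$. For arbitrary $A,U\subseteq E$, define
$$h_i(U)=\frac1{m_i(1-f_i)}\sum_{y\ne0}\Pr[Y_i=y]\,W_{k-1}(s+y,U)\in[0,2],$$
$$\Gamma(A,U)=\pi(A)\Big(W_{k-1}(s,U)+\sum_{i\in A}m_ih_i(U)\Big).$$
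Then $W_k(s,R)=\max_{A\subseteq R}\Gamma(A,R\setminus A)$.

Each $h_i$ involves at most two values of $y$. By induction we can compute partitions $\Pi_i$, with a common bound on their size and a common tolerance $\eta$, such that $d_{\Pi_i}(U,U')\le\eta$ implies $|h_i(U)-h_i(U')|\le2\delta$. Apply Fact 3, and refine the result by the partition for $W_{k-1}(s,\cdot)$. We obtain a bounded partition $\Pi'$ and $\eta'\in(0,\delta]$ such that $d_{\Pi'}(U,U')\le\eta'$ implies
$$|W_{k-1}(s,U)-W_{k-1}(s,U')|+\sum_{i\in E}m_i|h_i(U)-h_i(U')|=O(\delta).\tag{7}$$

Next we compute a bounded family $\mathcal U$ such that every set is within $\eta'$ of a member, in the distance $d_{\Pi'}$. Fact 2, with $R=R'=E$, gives a polynomial list that comes within $\eta'/2$ of every set. Let $\mathcal U$ be a maximal $\eta'/2$-separated subfamily of this list. Its size is bounded because $d_{\Pi'}$ is an $\ell_1$ distance between points of $[0,M]^{|\Pi'|}$.

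By induction, estimate $h_i(U^*)$ for every $i$ and every $U^*\in\mathcal U$. Refine $\Pi'$ using Fact 1, once with $g_i=h_i(U^*)$ for each $U^*\in\mathcal U$, and once with $g_i=-\ln(1-f_i)/m_i\in[0,2]$. Call the resulting bounded partition $\Pi$. We claim that
$$d_\Pi(A,A')\le\eta'\ \text{ and }\ d_\Pi(U,U')\le\eta'\quad\Longrightarrow\quad|\Gamma(A,U)-\Gamma(A',U')|=O(\delta).\tag{8}$$
To see this, choose $U^*\in\mathcal U$ near $U$. By (7), replacing both $U$ and $U'$ by $U^*$ changes the two values by $O(\delta)$. By the choice of $\Pi$, the sums of $m_ih_i(U^*)$ over $A$ and over $A'$ differ by $O(\delta)$. So do $\ln\pi(A)$ and $\ln\pi(A')$, and hence $\pi(A)$ and $\pi(A')$. The factor multiplying $\pi$ is at most $1+2M$, so (8) follows.

Finally, apply Fact 2 to $\Pi$ and $\eta'$. By (8), if $d_{\Pi^+}(R,R')\le\eta^+$, then every batch for $R$ is matched to within $O(\delta)$ by a canonical batch for $R'$, and conversely. This proves (a). For (b), use the induction hypothesis to estimate $\Gamma(A',R\setminus A')$ for all canonical $A'\subseteq R$, and return the best.

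Each level makes polynomially many calls to the level below, on numbers of polynomial length. Since $k$ is fixed, the total time is polynomial. ∎

### A.2 Proof of Lemma 6

Scale so that $T=1$, and ignore tests of cost greater than 1. Put
$$\rho=\delta^{-4},\qquad D=3(\rho/\delta+1)^2,\qquad\kappa=\delta/D,\qquad N=\rho/(\delta\kappa).$$
Note that $\rho^2\kappa\le\delta$. Call a test *cheap* if $c_i\le\kappa$, and *expensive* otherwise. Write $p_i^b=\Pr[X_i=b]$. The *$b$-weight* of a run is the total weight of the tests in it with outcome $b$. Increasing either the 0-weight or the 1-weight can only shrink the window.

**Choosing $P$.** For each $b$, sort the cheap tests with $p_i^b\ge\rho c_i$ by decreasing $p_i^ba_i/(\rho c_i)$. Let $P_b$ be the shortest prefix of cost at least 2, and let $t_b$ be the value of this ratio for its last test. If there is no such prefix, let $P_b$ be the whole list and put $t_b=0$. Define
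$$e_i^b=p_i^b\min(a_i/t_b,1)/c_i,$$
reading the minimum as 1 when $t_b=0$. Then $e_i^b\ge\rho$ on $P_b$, and $e_i^b\le\rho$ on all other cheap tests.

A cheap test outside $P_0\cup P_1$ is *$b$-rare* if $a_i>t_b$, and *$b$-steady* otherwise. A $b$-rare test has $p_i^b=e_i^bc_i\le\rho\kappa$, so no test is rare for both outcomes. The *type* of such a cheap test records, for each $b$, whether it is $b$-rare and the value $\lfloor e_i^b/\delta\rfloor$. There are at most $D$ cheap types. The type of an expensive test is the pair $(\lfloor c_i/(\delta\kappa)\rfloor,\lfloor p_i/(\delta\kappa)\rfloor)$.

List each type by decreasing weight, and cut $N$ consecutive *bundles* from the front. A cheap bundle is a shortest run of tests with cost at least 1. An expensive bundle has $1/\kappa$ tests. If the list is too short for $N$ bundles, keep the whole type and form no bundles. Otherwise keep only its bundles. Let $P$ consist of $P_0$, $P_1$ and all the kept tests. Its cost is bounded.

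**Rounding the probabilities.** For the analysis, we change the instance slightly. For an expensive test, round $p_i$ down to a multiple of $\delta\kappa$. For a $b$-rare test, replace $p_i^b$ by $1-\exp(-zc_i)$, where $z=\delta\lfloor e_i^b/\delta\rfloor\le\rho$ depends only on the type.

Each probability changes by at most $2\delta c_i$. Only the first unit of spending affects the loss, so the expected loss of any strategy changes by at most $2\delta$. It therefore suffices to work in the rounded instance, keeping the same types.

For a $b$-steady test, rounding changes $e_i^b$ by at most $4\delta\kappa\rho\le\delta$. Within a $b$-steady type, the values $e_i^b$ are now at most $2\rho$ and differ by at most $3\delta$. The contribution of a $b$-steady test to the $b$-weight has
$$\text{mean }e_i^bc_it_b\qquad\text{and variance at most }2\rho c_it_b^2.\tag{9}$$

**The simulation.** Let $\sigma$ be an optimal strategy that spends at most 1. For some $h\le N$, its expected spending on the $h$th bundles of all the types is at most $1/N$. Call the tests in these bundles the *reserve*. We run $\sigma$ and answer its requests as follows.

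1. For a test of $P$ outside the reserve, perform it and report its outcome.
2. For a reserve test, report an independently simulated outcome.
3. For an expensive test outside $P$, perform a fresh reserve test of the same type and report its outcome.
4. For a cheap test outside $P$, perform fresh reserve tests of its type until their cumulative cost is at least the cumulative cost of the requests of that type handled by this rule. If the type is steady for both outcomes, report an independently simulated outcome. Otherwise use the coupling below.

For a $b$-rare type, use a Poisson process of rate $z$ on $[0,\infty)$. The reserve tests occupy consecutive intervals whose lengths are their costs. A reserve test has outcome $b$ exactly when its interval contains a point. The strategy arranges this by drawing the points from their conditional law after seeing the outcome.

The requests of this type under rule 4 also occupy consecutive intervals starting at 0, with lengths equal to their costs. We report $b$ exactly when the request's interval contains a point. Rule 4 ensures that this part of the process has already been drawn.

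The answers given to $\sigma$ have exactly the product law of the rounded instance. The reserve never runs out. Our cost exceeds that of $\sigma$ by at most $\delta$ under rule 3, and by at most $D\kappa=\delta$ under rule 4.

**Comparing the weights.** Fix $b$. We compare our $b$-weight with the one reported to $\sigma$.

Rules 1 and 3 cause no deficit, since a reserve test is at least as heavy as every test of its type outside $P$.

For $b$-rare types, rule 4 causes no deficit unless the interval of some performed reserve test contains two points. We spend at most 2 under rule 4, so this has probability at most $\rho^2\kappa\le\delta$.

Under rule 2, an expensive test is requested with probability at most $1/(N\kappa)$. A $b$-rare test is reported to have outcome $b$ with probability at most $\rho/N$. By (9) and Markov's inequality, the $b$-steady tests contribute more than $t_b$ with probability at most $2\rho/N$. All three probabilities are $O(\delta)$.

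It remains to consider the $b$-steady types under rule 4. In each type we spend at least as much as $\sigma$. So the sum of the means in (9) over our tests is at least the corresponding sum over its requests, minus $3\delta t_b$. On each side, the weight minus this sum of means is a martingale of variance at most $4\rho t_b^2$. By Chebyshev's inequality, both deviations are at most $t_b\sqrt{\rho/\delta}$ except with probability $O(\delta)$.

Altogether, except with probability $O(\delta)$, our deficit in $b$-weight is at most
$$t_b\big(2+2\sqrt{\rho/\delta}\big)\le\delta\rho\,t_b/2.$$

**Covering the deficit.** If $t_b=0$, there is nothing to cover. Otherwise, when $\sigma$ stops, the unperformed tests of $P_b$ cost at least 1. For each such $b$, select a subset of them with cost between $\delta$ and $2\delta$. Then perform all the selected tests.

Over the subset selected for $b$, the sum $\sum_i\min(a_i/t_b,1)\mathbf 1[X_i=b]$ has mean at least $\delta\rho$ and variance at most its mean. It is therefore at least $\delta\rho/2$, except with probability $4/(\delta\rho)=O(\delta)$. This covers the deficit.

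With probability $1-O(\delta)$, our final window thus lies inside the window reported to $\sigma$. We have used only tests of $P$, and have spent at most $O(\delta)$ more than $\sigma$. Our expected loss is at most $\mathrm{opt}+O(\delta)$. ∎
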